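\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\e}{\mathrm{e}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}

\title{Limit points and short differences between primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Write $p_n$ for the $n$th prime, and let $f$ be a ``reasonable''
function with $f(T)/(\log T)^2\to\infty$. We prove unconditionally
that the normalized differences $(p_m-p_n)/f(p_n)$ are uniformly
distributed on logarithmic average, with at least the density
predicted by Hardy and Littlewood. In particular, their limit points
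fill $[0,\infty]$. This follows from a theorem of
Matom\"aki--Radziwi{\l}{\l} type for the primes: for almost all $y$,
neighboring intervals of length comparable to $f(y)$ contain primes
in asymptotically the same density. The range of lengths is the one
Selberg obtained on the Riemann hypothesis. We also treat ``chains''
of blocks of consecutive gaps. The proof combines sieve estimates
with a maximal form of the mean value theorem for Dirichlet
polynomials.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Write $p_n$ for the $n$th prime and put $d_n:=p_{n+1}-p_n$. In
Cram\'er's model the primes near $x$ resemble a Poisson process of
intensity $1/\log x$, and such a process avoids no distance.
Erd\H{o}s \cite{ERD} conjectured accordingly that every point of
$[0,\infty]$ is a limit point of $(d_n/\log p_n)$. Only the two
endpoints have been identified \cite{GPY,WES}. Banks, Freiberg and
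Maynard \cite{BFM} proved that the limit points have lower density at
least $1/8$. Pintz raised this to $1/4$, Baker and Freiberg \cite{BF}
carried his result to normalizations beyond the Erd\H{o}s--Rankin
function, and Merikoski \cite{MER} reached $1/3$. Lau \cite{LAU}, who
records a further improvement to $25/74$ by Lin, has recently deduced
the full conjecture from that of Elliott and Halberstam.

The unconditional arguments show that one of several proposed
distances must occur, or that one of several proposed normalizations
must work \cite{PIN}. They do not supply a distance named in advance,
and the difficulty remains when the primes need not be consecutive.
Given a function $f$, are there infinitely many pairs with
\begin{equation}\label{eq:question}
 0.49<(p_m-p_n)/f(p_n)<0.51\,?
\end{equation}
There would be none if the primes locally occupied only the first
$48\%$ of each period of length $f$. Their density there would be
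little more than twice the mean, and $2$ is the factor that sieve
methods lose to the parity problem.

What is known about \eqref{eq:question} comes from the theory of
primes in almost all short intervals. Jia's theorem \cite{JIA}, since
refined by Li \cite{LI}, gives solutions when $f(T)\ge T^{1/20+\eps}$.
The work of Guth and Maynard \cite{GM} gives their asymptotic number
when $f(T)\ge T^{2/15+\eps}$. On the Riemann hypothesis, Selberg's
theorem \cite{SEL} does the same whenever $f(T)/(\log T)^2\to\infty$.
We know of no earlier unconditional answer for a prescribed function
$f(T)=T^{o(1)}$ tending to infinity.

This paper answers the question unconditionally throughout Selberg's
range. There are three results. First, for $y$ outside a set of
logarithmic density zero,
\begin{equation}\label{eq:adjacent}
 \pi(y+2f(y))-\pi(y+f(y))=\pi(y+f(y))-\pi(y)+o(f(y)/\log y).
\end{equation}
The two intervals may also have different lengths and be far apart
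(Theorem \ref{thm:general}). Comparisons of this kind were proved for
multiplicative functions by Matom\"aki and Radziwi{\l}{\l} \cite{MR},
by a method that depends on the presence of small prime factors.
Second, the correlations of the primes at scale $f$, of every order,
are asymptotically constant on logarithmic average and at least as
large as predicted (Theorem \ref{thm:corr}). Third, successive blocks
of about $f(p_n)/\log p_n$ consecutive gaps almost always have
asymptotically equal sums (Theorem \ref{thm:chains}).

The ``reasonable'' functions to which these results apply are defined
in \S\ref{sec:main}. They include $(\log T)^2\log\log\log T$,
$(\log T)^A$ for $A>2$, $\exp(\sqrt{\log T})$, and $T^{\theta}$ for
$0<\theta\le 1/2$. For now we state one case.

\begin{theorem}\label{thm:main}
For real numbers $b>a\ge0$, let
\[
 N_n(a,b):=\#\{m: a<(p_m-p_n)/(\log p_n)^3\le b\}.
\]
There is a function $c(x)$ with $1\le c(x)\ll1$, independent of $a$
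and $b$, such that for all fixed $b>a\ge0$,
\begin{equation}\label{eq:pair}
 \frac1{\log x}\sum_{n\le x}\frac1n\cdot
 \frac{N_n(a,b)}{(\log p_n)^2}\sim c(x)(b-a)\qquad(x\to\infty).
\end{equation}
Moreover, $N_n(a,b)\ge1$ for all $n$ outside a set of logarithmic
density zero. Hence every point of $[0,\infty]$ is a limit of
$(p_m-p_n)/(\log p_n)^3$ along a sequence of pairs $m>n\to\infty$.
\end{theorem}

The proof also gives the following statement, with no logarithmic
weights. For fixed $b>a\ge0$ and \emph{all} large $x$,
\begin{equation}\label{eq:positive}
 \#\{n\le x:N_n(a,b)\ge1\}\gg_{a,b}x.
\end{equation}

We fall short of the conjectures in two respects. We do not settle
the conjecture of Erd\H{o}s, because our method needs
$f(T)/(\log T)^2$ to be large and so does not reach individual gaps
$d_n$. Nor do we prove that $c(x)\to1$, as the Hardy--Littlewood
conjecture predicts. That would amount to the prime number theorem
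in almost all intervals of length $(\log y)^3$.

\section{Notation and terminology}\label{sec:notation}

\begin{itemize}
\item[---] The letter $p$ denotes a prime, $\Lambda$ is von
Mangoldt's function, $\phi$ is Euler's function, and
$\vartheta(y):=\sum_{p\le y}\log p$.
\item[---] The \emph{density} of the primes in $(y,y+h]$ is
\[
 D(y,h):=(\vartheta(y+h)-\vartheta(y))/h.
\]
\item[---] A set $E\subseteq[1,\infty)$ has \emph{logarithmic density
zero} if $\int_{E\cap[1,x]}dy/y=o(\log x)$. For sets of integers the
integral is replaced by a sum.
\item[---] The measure \emph{attached} to an arithmetic function $g$
places mass $g(n)/n$ at the point $\log n$. We let $\mu$ be the
measure with mass $(\log p)/p$ at each point $\log p$. By Chebyshev's
estimate, every unit interval has $\mu$-measure $O(1)$.
\item[---] For a measure $\nu$ on $\mathbb R$ and $T>0$, we put
\[
 M_T\nu(u):=T\,\nu\big((u,u+1/T]\big).
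\]
The integral of $M_T\nu$ over $\mathbb R$ is the total mass of $\nu$.
\item[---] The Fourier transform of a finite measure is
$\widehat\nu(t):=\int \e^{-itu}\,d\nu(u)$.
\item[---] Constants implied by $O$ and $\ll$ are absolute unless a
dependence is shown or stated.
\end{itemize}

\section{Proof strategy}\label{sec:outline}

Suppose that \eqref{eq:adjacent} fails for many $y$ near $\e^k$. By
Plancherel's theorem, the Dirichlet polynomial of the primes near
$\e^k$ then has substantial $L^2$ mass at heights
$|t|\asymp T_k:=\e^k/f(\e^k)$. A sieve shows that its total mass at
all heights up to about $\e^k/k$ is bounded. So for each $k$ there are
only boundedly many bad dyadic ranges of heights. This is the
pigeonhole argument, and it leaves open the possibility that $T_k$ is
bad for every $k$.

We show that \emph{the bad heights cannot move with $k$}. After
removing the small primes, Chebyshev's identity expresses $\Lambda$
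as a sifted logarithm, which is easy to treat, minus a bilinear form.
Near $\e^k$ the bilinear form has Dirichlet polynomial
$\sum_jA_j(t)B_{k-j}(t)$, where $A_j$ and $B_j$ are supported near
$\e^j$. On a block of $K$ consecutive values of $j$ we use
\[
 \Big|\sum_jA_jB_{k-j}\Big|^2\le\sum_{j,j'}|A_jB_{k-j'}|^2 .
\]
The right-hand side involves products of all lengths within a factor
$\e^K$ of $\e^k$. It therefore yields a single majorant for $K$
consecutive values of $k$, and a sieve shows that this majorant has
bounded mass. The $K$ ranges $|t|\asymp T_k$ are essentially
disjoint, so most of them receive very little of that mass. Each of
the two factors lives on a set of density about $1/k$, which is why
we need $f(T)/(\log T)^2$ to be large.

Several ingredients are borrowed. The comparison of a short average
with a longer one through a mean square follows \cite{MR}. The
insertion of a sieve bound into the mean value theorem appears in
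\cite{TER,MMT}, and the distribution of sifted integers in almost all
short intervals goes back to Friedlander \cite{FRI}. Our use of
Chebyshev's identity and Cauchy's inequality to remove a dependence
on the length is akin to the proof of Hal\'asz's theorem in
\cite{GHS}. No information on zeros of the zeta function is needed.

\section{A modification of the mean value theorem}\label{sec:mvt}

\subsection{Main results}

Let $0<\eta\le1/10$, and let $K$ and $L$ be integers with
\begin{equation}\label{eq:KL}
 2\le K\le\eta^2L/2.
\end{equation}
Set
\begin{equation}\label{eq:zU}
 z:=\e^{\eta L},\qquad U_0:=\e^{L-2K}/L^2 .
\end{equation}
Call a positive integer \emph{rough} if it has no prime factor
$p\le z$, and let $\varrho$ be the indicator function of the rough
numbers. For integers $j\ge0$ define
\[
 A_j(t):=\sum_{\e^j<m\le\e^{j+1}}\frac{\varrho(m)\Lambda(m)}{m^{1+it}},
 \qquad
 B_j(t):=\sum_{\e^j<n\le\e^{j+1}}\frac{\varrho(n)}{n^{1+it}},
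\]
and put $A_j=B_j=0$ for $j<0$. Both vanish unless $\e^{j+1}>z$.
Finally, let
\[
 \cJ:=\{j\in\mathbb Z\cap[0,2L]:|j-L/2|>\eta^2L\},\qquad
 F_k(t):=\sum_{j\in\cJ}A_j(t)B_{k-j}(t).
\]

\begin{theorem}[Maximal mean value]\label{thm:max}
For every $U\ge1$,
\[
 \int_{-U}^{U}\max_{L-2\le k\le L+K+1}|F_k(t)|^2\,dt\ll_\eta1+U/U_0 .
\]
\end{theorem}

The point of the theorem is that no factor $K$ is lost in taking the
maximum.

\begin{corollary}\label{cor:bands}
Let $R\ge2$, and let $T_L,\dots,T_{L+K-1}$ satisfy
\begin{equation}\label{eq:Tk}
 R\le T_k\le U_0,\qquad T_{k+1}\ge\tfrac32T_k .
\end{equation}
With $w_k(t):=\min(R|t|/T_k,\,1,\,T_k/|t|)^2$, we have
\[
 \sum_{L\le k<L+K}\ \sum_{|k'-k|\le2}\
 \int_{\mathbb R}|F_{k'}(t)|^2w_k(t)\,dt\ll_\eta\log R .
\]
\end{corollary}

\begin{proof}[Deduction of Corollary \ref{cor:bands}]
For given $t$, there are $O(\log R)$ values of $k$ with
$|t|\le T_k\le R|t|$, and $w_k(t)$ decays geometrically on either side
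of them. Since $T_k\le U_0$, it follows that
\[
 \sum_kw_k(t)\ll(\log R)\min(1,U_0^2/t^2).
\]
Bound each $|F_{k'}|$ by the maximum in Theorem \ref{thm:max}, and
apply that theorem with $U=2^lU_0$ for $l\ge0$. The total is
$\ll_\eta(\log R)\sum_{l\ge0}4^{-l}(1+2^l)\ll\log R$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:max}}

We quote the upper bound sieve \cite[Theorem 2.2]{HR} and the
fundamental lemma \cite[Lemma 6.3]{IK} in the following form.

\begin{lemma}\label{lem:sieve}
Let $w\ge2$. From the integers in an interval of length $Y$, remove
$\omega(p)\le2$ residue classes modulo each prime $p\le w$. Let $S$ be
the number that remain, and let
$V_\omega:=\prod_{p\le w}(1-\omega(p)/p)$.
\begin{enumerate}
\item[(i)] If $Y\ge w$, then $S\ll YV_\omega$.
\item[(ii)] If $s\ge1$, then
$S=(1+O(\e^{-s}))YV_\omega+O(w^s\log w^s)$.
\end{enumerate}
\end{lemma}

In particular,
\begin{equation}\label{eq:roughcount}
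 \sum_{n\le Y}\varrho(n)\ll Y/(\eta L)\qquad(Y\ge z).
\end{equation}

\begin{lemma}\label{lem:det}
Suppose that $M\ge z/\e$, $N\ge\e^{\eta^2L}M$, $MN\le\e^{2L}$ and
$H\ge0$. The number of quadruples of rough numbers
$m,m'\in(M,\e M]$ and $n,n'\in(N,\e N]$ with $|mn-m'n'|\le H$ is
\[
 \ll_\eta MN/L^2+HMN/L^4 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:roughcount} there are $O_\eta(MN/L^2)$ pairs $(m,n)$, and
each product $mn$ has $O_\eta(1)$ divisors. This accounts for the
quadruples with $mn=m'n'$.

For the others, fix $m$ and $m'$, let $g:=(m,m')$, and write
$mn-m'n'=gh$ with $0<|h|\le H/g$. For given $h$ the solutions have the
form
\[
 n=n_0+vm'/g,\qquad n'=n_0'+vm/g,
\]
where the integer $v$ lies in an interval of length $\e Ng/M$. Let
$w:=\e^{\eta^2L}\le z$. A prime $p\le w$ divides neither $m$ nor $m'$.
Hence each of the conditions $p\nmid n$ and $p\nmid n'$ removes one
class of $v$ modulo $p$, and the two classes differ unless $p\mid h$.
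By Lemma \ref{lem:sieve}\,(i), the number of admissible $v$ is
\[
 \ll_\eta\frac{Ng}{ML^2}\cdot\frac{|h|}{\phi(|h|)} .
\]
Summing over $h$ gives $O_\eta(HN/(ML^2))$, and there are
$O_\eta(M^2/L^2)$ pairs $(m,m')$.
\end{proof}

\begin{lemma}\label{lem:mean}
If $j\in\cJ$, $|j+l-L|\le2K$ and $U\ge1$, then
\[
 \int_{-U}^U|A_j(t)B_l(t)|^2\,dt\ll_\eta L^{-2}(1+U/U_0).
\]
\end{lemma}

\begin{proof}
We may assume that $\e^j,\e^l\ge z/\e$. By \eqref{eq:KL},
\[
 |j-l|\ge|2j-L|-2K\ge\eta^2L .
\]
So Lemma \ref{lem:det} applies with $\{M,N\}=\{\e^j,\e^l\}$ in the
appropriate order. Put $Y:=\e^{j+l}$.

The function $(\sin(t/2U)/(t/2U))^2$ is $\gg1$ on $[-U,U]$. Its Fourier
transform is $O(U)$ and is supported on $[-1/U,1/U]$. Therefore
\[
 \int_{-U}^U\Big|\sum_nc_nn^{-it}\Big|^2dt
 \ll U\sum_{|\log(n/n')|\le1/U}|c_nc_{n'}|
\]
for any finitely supported sequence $(c_n)$. In $A_jB_l$, each pair of
rough factors carries a coefficient $O(L/Y)$, and the condition of
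summation forces $|n-n'|\le\e^2Y/U$. The integral in the lemma is thus
\[
 \ll_\eta\frac{UL^2}{Y^2}\Big(\frac Y{L^2}+\frac{Y^2}{UL^4}\Big)
 =\frac UY+\frac1{L^2}.
\]
It remains to note that $Y\ge\e^{L-2K}=L^2U_0$.
\end{proof}

\begin{proof}[Deduction of Theorem \ref{thm:max}]
Partition $\cJ$ into at most $3L/K$ sets $\cB$, each contained in a
run of $K$ consecutive integers. Two applications of Cauchy's
inequality give
\[
 |F_k|^2\le\frac{3L}K\sum_{\cB}\Big|\sum_{j\in\cB}A_jB_{k-j}\Big|^2
 \le\frac{3L}K\sum_{\cB}\sum_{j,j'\in\cB}|A_jB_{k-j'}|^2 .
\]
Put $l=k-j'$. Then $|j+l-k|\le K-1$, so $|j+l-L|\le2K$ whenever
$L-2\le k\le L+K+1$. Each pair $(j,l)$ occurs at most once. For every
such $k$ we therefore have
\[
 |F_k(t)|^2\le\frac{3L}K\sum_{j\in\cJ}\
 \sum_{l:\,|j+l-L|\le2K}|A_j(t)B_l(t)|^2 .
\]
The right-hand side does not depend on $k$, and it has $O(LK)$ terms.
Integrate it using Lemma \ref{lem:mean}.
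\end{proof}

\section{A modification of Matom\"aki--Radziwi{\l}{\l}}\label{sec:MR}

\begin{theorem}\label{thm:compare}
For every $\eps>0$ there is a constant $C_0$ with the following
property. Let $R\ge2$, and let $K$ and $L$ be integers with
$C_0\log R\le K\le L/C_0$. Let $U_0$ be as in \eqref{eq:zU}, and
suppose that $T_L,\dots,T_{L+K-1}$ satisfy \eqref{eq:Tk}. Then
\[
 \sum_{L\le k<L+K}\int_{k-1}^{k+2}
 \big|M_{T_k}\mu(u)-M_{T_k/R}\mu(u)\big|\,du\le\eps K .
\]
\end{theorem}

We keep the notation of \S\ref{sec:mvt}. Let $\lambda$ be the measure
attached to $\varrho(n)\log n$, and let
$V:=\prod_{p\le z}(1-1/p)\asymp1/(\eta L)$.

\begin{lemma}\label{lem:rough}
Suppose that $K$ is sufficiently large in terms of $\eta$. For
$L\le k<L+K$ and $1\le T\le U_0$,
\[
 \int_{k-1}^{k+2}|M_T\lambda(u)-Vu|\,du\ll\eta .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:KL}, $L$ is also large. Put
\[
 H:=\lceil L\e^K\rceil,\qquad Y:=\e^{k+3},\qquad s:=1/(2\eta),\qquad
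 S(n):=\sum_{h=1}^H\varrho(n+h).
\]
Define
\[
 \mathfrak S(h):=V^{-2}\prod_{p\le z}
 \Big(1-\frac2p+\frac{\mathbf 1_{p\mid h}}p\Big).
\]
Expanding the product gives $\mathfrak S(h)=\sum_{d\mid h}c_d$, where
$c_d\ge0$ and $\sum_dc_d/d=1$. Hence
$\sum_{1\le h\le v}\mathfrak S(h)\le v$ for all $v\ge0$, and the sum of
$\mathfrak S(h-h')$ over distinct $h,h'\in[1,H]$ is at most $H^2$.

Apply Lemma \ref{lem:sieve}\,(ii) with $w=z$. Its remainder term is
$O(L\e^{L/2})$, which is $O(\e^{-s}YV^2)$. We obtain
\begin{align*}
 \sum_{n\le Y}S(n)&=(1+O(\e^{-s}))YVH,\\
 \sum_{n\le Y}S(n)^2&\le(1+O(\e^{-s}))Y(VH+V^2H^2).
\end{align*}
Consequently $\sum_{n\le Y}(S(n)-VH)^2\ll Y(VH+\e^{-s}V^2H^2)$. Since
$VH\gg\e^K$, Cauchy's inequality gives
\begin{equation}\label{eq:L1}
 \sum_{n\le Y}|S(n)/H-V|\ll YV(\e^{-K/2}+\e^{-s/2})\ll\eta Y/L .
\end{equation}

For $u\in[k-1,k+2]$, let $W_u(v):=T(\log v)/v$ when
$u<\log v\le u+1/T$, and $W_u(v):=0$ otherwise. Then
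$M_T\lambda(u)=\sum_n\varrho(n)W_u(n)$. The total variation of $W_u$ is
$O(TL\e^{-L})$. Replacing $\varrho(n)$ by $\varrho(n+h)$, where
$1\le h\le H$, therefore alters the sum by
\[
 \ll HTL\e^{-L}\ll\e^{-K}.
\]
Comparison with an integral gives $\sum_nW_u(n)=u+O(1)$. Averaging
over $h$, we find that
\[
 |M_T\lambda(u)-Vu|\ll\e^{-K}+V+\sum_n|S(n)/H-V|\,W_u(n).
\]
Now $\int_{k-1}^{k+2}W_u(n)\,du\ll L/Y$, and this integral vanishes
for $n>Y$. The lemma follows from \eqref{eq:L1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compare}]
We choose $\eta$ small in terms of $\eps$, and then $C_0$ large in
terms of $\eta$. Thus \eqref{eq:KL} holds and Lemma \ref{lem:rough}
applies. Since $\varrho$ is completely multiplicative, Chebyshev's
identity gives
\begin{equation}\label{eq:cheb}
 \varrho(n)\Lambda(n)=\varrho(n)\log n
 -\sum_{\substack{ab=n\\ b>1}}\varrho(a)\Lambda(a)\varrho(b).
\end{equation}

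Fix $k$ with $L\le k<L+K$. If $T\ge1$, the values of $M_T\mu$ on
$[k-1,k+2]$ depend only on the restriction of $\mu$ to $(k-1,k+3]$.
If $\log ab$ lies in this interval, with $a\in(\e^j,\e^{j+1}]$ and
$b\in(\e^l,\e^{l+1}]$, then $|j+l-k|\le2$. Let $\nu_k$ be the measure
attached to the part of the convolution in \eqref{eq:cheb} with
$j\in\cJ$ and $|j+l-k|\le2$, so that
\[
 \widehat{\nu_k}=\sum_{|k'-k|\le2}F_{k'} .
\]
On $(k-1,k+3]$ we then have
\[
 \mu=\lambda-\nu_k-\sigma_k .
\]
Here $\sigma_k$ is a nonnegative measure on that interval, which
accounts for the proper prime powers and for the terms with
$|j-L/2|\le\eta^2L$. We have $A_j(0)\ll1$, and $B_l(0)\ll1/(\eta L)$ by
\eqref{eq:roughcount}. The mass of $\sigma_k$ is therefore
\[
 \ll\e^{-L/3}+\eta^2L/(\eta L)\ll\eta .
\]
Apply Lemma \ref{lem:rough} with $T=T_k$ and with $T=T_k/R$. The main
terms cancel, and by Cauchy's inequality
\begin{equation}\label{eq:split}
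 \int_{k-1}^{k+2}|M_{T_k}\mu-M_{T_k/R}\mu|\,du
 \ll\eta+\|M_{T_k}\nu_k-M_{T_k/R}\nu_k\|_{L^2(\mathbb R)} .
\end{equation}

The Fourier transform of $M_T\nu_k$ is $\widehat{\nu_k}(t)\Phi(t/T)$,
where $\Phi(\xi):=\int_0^1\e^{i\xi v}\,dv$. We have
\[
 |\Phi(\xi)-\Phi(R\xi)|\ll\min(R|\xi|,1,1/|\xi|).
\]
Plancherel's theorem and Corollary \ref{cor:bands} now give
\[
 \sum_{L\le k<L+K}\|M_{T_k}\nu_k-M_{T_k/R}\nu_k\|_{L^2(\mathbb R)}^2
 \ll_\eta\log R .
\]
The sum of \eqref{eq:split} over $k$ is thus
$O(\eta K)+O_\eta(\sqrt{K\log R})$. Since $\log R\le K/C_0$, our choice
of $\eta$ and $C_0$ makes this at most $\eps K$.
\end{proof}

\section{Main Theorem and Deduction of Theorem \ref{thm:main}}
\label{sec:main}

\begin{definition}
A positive function $f$ on an interval is \emph{regular} if $f(y)$ is
nondecreasing and $f(y)/\sqrt y$ is nonincreasing. A function is
\emph{reasonable} if it is regular on some half-line $[y_0,\infty)$,
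satisfies $f(y)\le\sqrt y$ there, and $f(y)/(\log y)^2\to\infty$.
\end{definition}

A regular function is locally Lipschitz, with $0\le f'(y)\le f(y)/(2y)$
almost everywhere.

\begin{theorem}\label{thm:general}
For every $\eps>0$ there is a constant $C$ with the following
property. Let $Q\ge2$, $|s|\le Q$, $x\ge C$ and $X\ge Q^Cx$. Let $f$
and $h$ be regular on $[x,X]$, and suppose that throughout this
interval
\[
 Q^C(\log y)^2\le f(y)\le\sqrt y,\qquad f(y)/Q\le h(y)\le Qf(y).
\]
Then
\begin{equation}\label{eq:general}
 \int_x^X\big|D(y+sf(y),h(y))-D(y,f(y))\big|\,\frac{dy}y
 \le\eps\log(X/x).
\end{equation}
\end{theorem}

The case $s=1$, $h=f$ gives \eqref{eq:adjacent} for every reasonable
$f$. The parameter $Q$ need not be bounded. For example, let $f$ be a
constant $H$ with $(\log X)^3\le H\le\min(\sqrt x,X/x)$. For large $x$
we may then take $Q=H^{1/(3C)}$, so that the lengths being compared
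differ by a power of $H$.

\begin{lemma}\label{lem:window}
Let $k\in\mathbb Z$, $T\ge T'\ge1$ and $0<\eps\le1$. Let $\alpha$ and
$\beta$ be functions on $[k,k+1]$ with Lipschitz constant at most
$1/2$, such that
\[
 |\alpha|,|\beta|\le\eps/T',\qquad\beta-\alpha\ge1/(\eps T).
\]
Write $I(u):=(u+\alpha(u),u+\beta(u)]$. Then
\[
 \int_k^{k+1}\Big|\frac{\mu(I(u))}{|I(u)|}-M_{T'}\mu(u)\Big|\,du
 \ll\eps+\int_{k-1}^{k+2}|M_T\mu-M_{T'}\mu|\,du .
\]
\end{lemma}

\begin{proof}
For $0\le\theta\le1$ put
$v_\theta(u):=u+(1-\theta)\alpha(u)+\theta\beta(u)$. This map takes
values in $[k-1,k+2]$ and has derivative at least $1/2$ almost
everywhere.

The quantities $\mu(I(u))$ and $\int_{I(u)}M_T\mu$ differ by at most
the mass lying within $1/T$ to the right of an endpoint of $I(u)$.
Hence
\[
 \Big|\frac{\mu(I(u))}{|I(u)|}-\int_0^1M_T\mu(v_\theta(u))\,d\theta\Big|
 \le\eps\big(M_T\mu(v_0(u))+M_T\mu(v_1(u))\big).
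\]
After a change of variables, the right-hand side integrates to
$O(\eps)$. The same change of variables shows that replacing
$M_T\mu(v_\theta(u))$ by $M_{T'}\mu(v_\theta(u))$ costs at most
$2\int_{k-1}^{k+2}|M_T\mu-M_{T'}\mu|$. Finally,
$|M_{T'}\mu(v_\theta(u))-M_{T'}\mu(u)|$ is at most $T'$ times the mass
lying within $\eps/T'$ of $u$ or of $u+1/T'$. This also integrates to
$O(\eps)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
We may assume that $\eps\le1$, and it suffices to prove
\eqref{eq:general} with $O(\eps)$ in place of $\eps$. Let $C_0$ be as
in Theorem \ref{thm:compare}, and put
\[
 R:=(10Q/\eps)^2,\qquad K:=\lceil C_0\log R\rceil .
\]
Note that $K\ll_\eps\log Q$. For each integer $k$ with
$[k,k+1]\subseteq[\log x,\log X]$, set
\[
 S_k:=\e^k/f(\e^k),\qquad T_k:=R^{1/2}S_k .
\]
The hypotheses on $f$ give $S_k\ge\e^{k/2}\ge Q^C$ and
$S_{k+1}\ge\e^{1/2}S_k$. In particular $T_k\ge R$ if $C$ is large.

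Let $y=\e^u$ with $u\in[k,k+1]$. Then $1/(\e S_k)\le f(y)/y\le1/S_k$.
Define
\[
 \alpha(u):=\log\Big(1+\frac{sf(y)}y\Big),\qquad
 \beta(u):=\log\Big(1+\frac{sf(y)+h(y)}y\Big).
\]
For large $C$ these functions satisfy
\[
 |\alpha|,|\beta|\le10Q/S_k,\qquad\beta-\alpha\ge1/(10QS_k),
\]
and by regularity their derivatives are $O(Q/S_k)$. Thus Lemma
\ref{lem:window} applies with $T=T_k$ and $T'=T_k/R$. Also
\[
 D(y+sf(y),h(y))=(1+O(Q/S_k))\,\mu(I(u))/|I(u)|,
\]
and $Q/S_k\le Q^{1-C}\le\eps$. All of this holds equally with $(0,f)$
in place of $(s,h)$. By the triangle inequality, the part of the
integral in \eqref{eq:general} over $[\e^k,\e^{k+1}]$ is
\begin{equation}\label{eq:unit}
 \ll\eps+\int_{k-1}^{k+2}|M_{T_k}\mu-M_{T_k/R}\mu|\,du .
\end{equation}

Group the values of $k$ into runs $L\le k<L+K$, leaving fewer than $K$
unused. As $L\ge2C\log Q$, we have $K\le L/C_0$ for large $C$. Within
a run,
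\[
 T_k\le R^{1/2}\e^{L+K}Q^{-C}L^{-2}\le\e^{L-2K}L^{-2},
\]
again for large $C$. So Theorem \ref{thm:compare} applies, and by
\eqref{eq:unit} each run contributes $O(\eps K)$.

The rest of $[x,X]$ is a union of $O(K)$ intervals $[Y,Y']$ with
$Y'\le\e Y$. On such an interval $h(y)\asymp h(Y)$, and the derivative
of $y+sf(y)$ is at least $1/2$. Each prime is therefore counted in
$D(y+sf(y),h(y))$ for a set of $y$ of measure $O(h(Y))$, and likewise
with $(0,f)$ in place of $(s,h)$. By Chebyshev's estimate the interval
contributes $O(1)$. Finally, $K\le\eps C\log Q\le\eps\log(X/x)$ for
large $C$.
\end{proof}

We turn to correlations. From now on $f$ is a fixed reasonable
function, $o(1)$ refers to the limit $\min(x,X/x)\to\infty$, and
\[
 \EE\,g:=\frac1{\log(X/x)}\int_x^Xg(y)\,\frac{dy}y .
\]

\begin{theorem}\label{thm:corr}
Fix $r\ge1$ and real numbers $a_i<b_i$ for $i\le r$. Put
\[
 \Pi(p):=\prod_{i=1}^rD\big(p+a_if(p),(b_i-a_i)f(p)\big),\qquad
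 c_r:=\EE\,D(y,f(y))^{r+1}.
\]
Then $1+o(1)\le c_r\ll_r1$,
\begin{equation}\label{eq:corr}
 \frac1{\log(X/x)}\sum_{x<p\le X}\frac{\log p}p\,\Pi(p)=c_r+o(1),
\end{equation}
and
\begin{equation}\label{eq:zero}
 \frac1{\log(X/x)}\sum_{\substack{x<p\le X\\ \Pi(p)=0}}\frac{\log p}p
 =o(1).
\end{equation}
\end{theorem}

\begin{proof}
Call a function $y\mapsto D(y+sf(y),cf(y))$, with $s\in\mathbb R$ and
$c>0$ fixed, a \emph{window}. We use the standard estimate
\[
 \int_{Y/2}^{4Y}D(y,h)^j\,dy\ll_jY\qquad(\log Y\le h\le Y,\ j\in\mathbb N).
\]
It follows from the upper bound sieve for prime tuples
\cite[Theorem 5.7]{HR} and Gallagher's average of the singular series
\cite{GAL}. By regularity and a change of variables, each window $g$
satisfies
\begin{equation}\label{eq:moments}
 \int_Y^{\e Y}g(y)^j\,\frac{dy}y\ll_j1
\end{equation}
for all large $Y$. Theorem \ref{thm:general} shows that
$\EE|g(y)-D(y,f(y))|=o(1)$. Interpolating with the case $j=r+2$ of
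\eqref{eq:moments}, we get $\EE|g(y)-D(y,f(y))|^{r+1}=o(1)$. By
H\"older's inequality, any windows $g_0,\dots,g_r$ therefore satisfy
\begin{equation}\label{eq:product}
 \EE\,g_0g_1\cdots g_r=c_r+o(1),
\end{equation}
and $c_r\ll_r1$.

Fix a small $\tau>0$ and let $g_0(y):=D(y,\tau f(y))$. The $y$ with
$y<p\le y+\tau f(y)$ form an interval of length $(1+o(1))\tau f(p)$ as
$p\to\infty$. So for any nonnegative function $\Psi$ supported on the
primes in $(x,X]$,
\begin{equation}\label{eq:unfold}
 \sum_p\frac{\log p}p\,\Psi(p)
 =(1+o(1))\int_{x/2}^X\frac1{\tau f(y)}
 \sum_{y<p\le y+\tau f(y)}\Psi(p)\log p\ \frac{dy}y .
\end{equation}
In each use of this formula below, the ranges $y\le x$ and $y\ge X/2$
contribute a bounded amount, by \eqref{eq:moments} and H\"older's
inequality. Taking $\Psi=1$ on $(x,X]$ and using Mertens' estimate, we
get $\EE g_0=1+o(1)$. Hence $\EE D(y,f(y))=1+o(1)$, and Jensen's
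inequality gives $c_r\ge1+o(1)$.

Let $g_i^{\pm}(y)$ be the density of the primes in
\[
 \big(y+(a_i\mp2\tau)f(y),\ y+(b_i\pm2\tau)f(y)\big].
\]
If $y$ is large and $y<p\le y+\tau f(y)$, then
$(p+a_if(p),p+b_if(p)]$ contains the smaller of these two intervals
and is contained in the larger. Therefore
\begin{equation}\label{eq:sandwich}
 (1-O(\tau))\prod_{i\le r}g_i^-(y)\le\Pi(p)
 \le(1+O(\tau))\prod_{i\le r}g_i^+(y),
\end{equation}
with implied constants depending on the $a_i$ and $b_i$. Take
$\Psi=\Pi$ in \eqref{eq:unfold} and apply \eqref{eq:product}. The
left-hand side of \eqref{eq:corr} is then $(1+O(\tau))c_r+o(1)$, and
$\tau$ is arbitrary.

If $\Pi(p)=0$ in \eqref{eq:sandwich}, then some $g_i^-(y)$ vanishes,
so $g_0(y)\le\sum_i|g_0(y)-g_i^-(y)|$. By \eqref{eq:unfold}, the
left-hand side of \eqref{eq:zero} is at most
$2\sum_i\EE|g_0-g_i^-|+o(1)$, which is $o(1)$.
\end{proof}

\begin{proof}[Deduction of Theorem \ref{thm:main} and of
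\eqref{eq:positive}]
Take $f(y)=(\log y)^3$, $r=1$ and $(a_1,b_1)=(a,b)$. As $n\to\infty$,
\[
 \frac{\log p_n}{p_n}\sim\frac1n,\qquad
 \Pi(p_n)=(1+o(1))\frac{N_n(a,b)}{(b-a)(\log p_n)^2}.
\]
Apply Theorem \ref{thm:corr} with $X=p_N$ and $x=\log X$. Since
$\Pi(p)\ll_{a,b}\log p$, the primes $p\le x$ contribute
$O_{a,b}((\log\log X)^2)$ to either sum. Thus \eqref{eq:corr} gives
\eqref{eq:pair} for the sum over $n\le N$, with $c(N):=\max(1,c_1)$.
Similarly, \eqref{eq:zero} shows that $N_n(a,b)\ge1$ outside a set of
logarithmic density zero.

For \eqref{eq:positive}, take instead $x=X/B$, where $B$ is a large
constant depending on $a$ and $b$. By \eqref{eq:zero} and Mertens'
estimate, the sum of $(\log p)/p$ over the primes $p\in(X/B,X]$ with
$\Pi(p)>0$ is at least $1$ for all large $X$. There are therefore at
least $X/(B\log X)$ such primes.
\end{proof}

Our last result concerns ``chains'' of blocks of consecutive gaps. It
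applies, for instance, to blocks of about $(\log n)^{1+\eps}$ gaps.

\begin{theorem}\label{thm:chains}
Fix an integer $a\ge2$ and a reasonable function $f$. For large $n$,
let $m=m(n):=\lceil f(p_n)/\log p_n\rceil$ and
\[
 d_{n,j}:=p_{n+jm}-p_{n+(j-1)m}\qquad(1\le j\le a).
\]
For each $\eps>0$, we have $\max_{j\le a}|d_{n,j}/d_{n,1}-1|\le\eps$
for all $n$ outside a set of logarithmic density zero.
\end{theorem}

\begin{proof}
Fix a large number $B$ and put $\tau:=B^{-3}$. For integers
$0\le l\le(a+2)B/\tau$, let $g_l(y):=D(y+l\tau f(y),\tau f(y))$. Call
$y$ \emph{good} if
\[
 1/B\le g_0(y)\le B\qquad\text{and}\qquad
 |g_l(y)-g_0(y)|\le\tau g_0(y)\ \text{ for every }l.
\]
At a point that is not good,
\[
 g_0\le1/B+g_0^2/B+\tau^{-1}\sum_l|g_l-g_0| .
\]
By \eqref{eq:moments} and Theorem \ref{thm:general}, the right-hand
side has mean $O(1/B)+o(1)$. It follows from \eqref{eq:unfold} that,
outside a set of $n$ of upper logarithmic density $O(1/B)$, there is a
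good $y$ with $y<p_n\le y+\tau f(y)$.

Let $n$ be large and let $y$ be such a point. Each of the intervals
defining the $g_l(y)$ contains $(1+O(\tau))\tau g_0(y)m$ primes. Hence
\[
 \pi(p_n+sf(y))-\pi(p_n)=(s+O_a(\tau B))\,g_0(y)m
 \qquad(0\le s\le(a+1)B).
\]
For $0\le j\le a$ this gives
$p_{n+jm}-p_n=(j/g_0(y)+O_a(\tau B))f(y)$. Consequently
\[
 d_{n,j}=(1+O_a(1/B))f(y)/g_0(y)\qquad(1\le j\le a).
\]
Since $B$ may be taken arbitrarily large, the theorem follows.
\end{proof}

\end{document}
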